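\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}

\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{Bounded Hamiltonian flows with nonzero Calabi invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
On every product of two-spheres whose areas are not all equal,
we find a nonzero Hamiltonian $F \geq 0$, supported in a displaceable
Darboux chart, whose flow is bounded in Hofer's metric.
Thus Ostrover's linear lower bound does not pass from the universal cover
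to the Hamiltonian group, and this group has no Calabi quasimorphism.
\end{abstract}
\maketitle

The group $\Ham(M)$ of Hamiltonian diffeomorphisms of a symplectic manifold
carries a bi-invariant metric, discovered by Hofer \cite{Hof} and shown to be
nondegenerate in general by Lalonde-McDuff \cite{Lal-McD1}.
There are several ways to produce large distances in this metric.
One uses Lagrangian intersections, as in Polterovich \cite{Pol}.
Another uses the boundary depth, as in Usher \cite{Ush}.
A third uses the Calabi invariant, that is, the integral of the Hamiltonian.
On an exact manifold of finite volume the Calabi invariant divided by the volume
is a lower bound for Hofer's norm, see Eliashberg-Polterovich \cite{Eli-Pol}.
Finiteness of the volume matters here: Sikorav \cite{Sik} proved that the
Hamiltonian diffeomorphisms generated in a fixed ball form a bounded subset of
$\Ham(\bR^{2n})$.

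Ostrover \cite{Ost1} brought the third method to closed manifolds.
Take a function $F$ with nonzero integral which is supported in a displaceable
open set. We call its flow an {\em Ostrover flow}.
Such flows exist on every closed symplectic manifold, and they always go to
infinity at linear speed in the universal cover of $\Ham(M)$.
This leads to the question whether they always go to infinity in $\Ham(M)$
itself, which would give a uniform proof that Hofer's metric has infinite
diameter. The answer is yes whenever the asymptotic spectral invariant descends
from the universal cover. Descent was proved by Schwarz \cite{Sch} for
symplectically aspherical manifolds, by Entov-Polterovich \cite{Ent-Pol1} for
$\bC P^n$ and the monotone $S^2 \times S^2$, by McDuff \cite{McD} under various
conditions on the quantum homology and the first Chern class, and by
Branson \cite{Bra} for monotone products of projective spaces.

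In the other direction, Ostrover \cite{Ost2} showed that the spectral
quasimorphism of a non-monotone $S^2 \times S^2$ does not descend, and
Kislev \cite{Kis} found compactly supported Hamiltonian loops with nonzero
Calabi invariant on a non-exact open manifold. These results, which are the
closest to ours, show that the usual estimates can be unavailable.
To our knowledge no bounded Ostrover flow was known.

In this paper we answer the question in the negative, in every dimension
$2n \geq 4$. There is a bounded Ostrover flow on $\Sigma \times Y$ whenever $Y$
is a closed manifold with a nontrivial Hamiltonian $SU(2)$-action and $\Sigma$
is a closed surface of large enough area.
On a product of two-spheres there is one if and only if the areas are not all
equal, and then $F$ can be chosen nonnegative and supported in a convex Darboux
chart. It follows that the Hamiltonian group of such a product has no Calabi
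quasimorphism, continuous or not. Our charts have a definite size, and we do not
decide the question for flows supported in arbitrarily small round balls.

The construction is elementary. As in Sikorav \cite{Sik} and
Eliashberg-Polterovich \cite{Eli-Pol}, we bound Hofer's norm by writing a
diffeomorphism in terms of commutators. The commutators come from half-turns of
the fibres in two different product structures on the same region.
For $Y = S^2$ these half-turns are the maps attached to the symmetric probes of
Abreu-Borman-McDuff \cite{Abr-Bor-McD} and Brendel \cite{Bre}.
The main point is that the second half-turn, although it does not reverse our
Hamiltonian, does reverse its flow at integer times.

We proceed as follows.
In \S 1 we recall Hofer's norm, the Calabi homomorphism and the known lower bounds.
Half-turns are introduced in \S 2, and the second product structure in \S 3.
The bounded flows are constructed in \S 4, and in \S 5 we move them into Darboux
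charts. In \S 6 we combine these theorems with the results recalled in \S 1.

\section{Hofer's norm and the Calabi homomorphism}
\label{sec:Hofer}

\subsection{Hofer's norm}

Let $(M, \omega)$ be a connected symplectic manifold of dimension $2n$ without
boundary. Functions are integrated against $\omega^n/n!$.
A compactly supported function $H$, possibly depending on time, has a vector
field $X_H$ defined by $\iota_{X_H}\omega = -dH$, and a flow $\phi^t_H$.
The maps $\phi^1_H$ form the group $\Ham(M)$.
If $H$ and $K$ do not depend on time and $g$ is a symplectomorphism, then
$$g^{-1} \phi^t_H g = \phi^t_{H \circ g}, \qquad
\phi^t_{H+K} = \phi^t_H \phi^t_K \;\; \text{ if } \{H, K\} = 0.$$
{\em Hofer's norm} is
$$\|\phi\| = \inf_{\phi^1_H = \phi} \int_0^1 (\max H_t - \min H_t)\, dt.$$
It satisfies the triangle inequality, and it is unchanged by inversion and by
conjugation. We write $[f, g] = f g^{-1} f^{-1} g$.
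This is a conjugate of $g^{-1}$ multiplied by $g$, so
\begin{equation} \label{eqn:commutator}
\|[f, g]\| \leq 2\|g\|
\end{equation}
for all $f, g \in \Ham(M)$.
For a connected open subset $U \subset M$, extension by the identity embeds
$\Ham(U)$ in $\Ham(M)$ and does not increase the norm.
Taking the infimum over paths in a fixed homotopy class, one gets a pseudo-norm
on the universal cover $\widetilde{\Ham}(M)$.

\subsection{The Calabi homomorphism and Ostrover flows}

If $\omega$ is exact on $U$, the {\em Calabi homomorphism}
$\Cal_U: \Ham(U) \to \bR$ is well defined by
$$\Cal_U(\phi^1_H) = \int_0^1 \Big( \int_U H_t \Big) dt.$$
Now let $M$ be closed. An open set $U \subset M$ is {\em displaceable} if
$h(U) \cap \overline{U} = \emptyset$ for some $h \in \Ham(M)$.
An {\em Ostrover flow} is the flow of a time-independent function $F$, with
compact support in a displaceable open set, such that $\int_M F \neq 0$.
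It is {\em bounded} if $\sup_{t \in \bR} \|\phi^t_F\| < \infty$ in $\Ham(M)$.

The asymptotic spectral invariant is a function on $\widetilde{\Ham}(M)$ whose
absolute value is at most Hofer's pseudo-norm. On the lift $\tilde{\phi}^t_F$ of
an Ostrover flow it equals $\pm t\int_M F/\Vol(M)$,
see \cite{Ost1, Ent-Pol2, McD}. Hence
\begin{equation} \label{eqn:Ostrover}
\|\tilde{\phi}^t_F\| \geq \frac{|t|}{\Vol(M)} \Big| \int_M F \Big|.
\end{equation}
When this invariant descends to $\Ham(M)$, the same bound holds for
$\|\phi^t_F\|$. We record three such cases.
The first two are due to McDuff \cite{McD}.
In the third, Branson \cite{Bra} proved the vanishing of the mixed action-Maslov
homomorphism, which is the obstruction to descent on a monotone manifold
\cite{Ent-Pol3, McD}.

\begin{theorem} \label{thm:descent}
Every Ostrover flow on a closed symplectic manifold $M^{2n}$ is unbounded if one
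of the following holds:
\begin{itemize}
\item[(a)] The quantum product is undeformed and $H_2(M)$ has rank greater than one.
\item[(b)] The minimal Chern number is at least $n+1$ and the even cohomology is
generated by $H^2(M)$.
\item[(c)] $M$ is a monotone product of complex projective spaces.
\end{itemize}
\end{theorem}

\subsection{Calabi quasimorphisms}

A function $q: \Ham(M) \to \bR$ is a {\em quasimorphism} if
$q(fg) - q(f) - q(g)$ is bounded. Such a function is bounded on the set of
products of $m$ commutators, for each fixed $m$.
Following Entov-Polterovich \cite{Ent-Pol1}, we call $q$ a
{\em Calabi quasimorphism} if it restricts to $\Cal_U$ on $\Ham(U)$ for every
displaceable open set $U$ on which $\omega$ is exact.
In case (c) above, the Calabi quasimorphisms of \cite{Ent-Pol1} descend from the
universal cover to $\Ham(M)$, again by \cite{Ent-Pol3, Bra}.

The Floer theoretic results quoted in this section are needed only for the
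converse statements in \S \ref{sec:consequences}.

\section{Hamiltonian $SU(2)$-actions and half-turns}
\label{sec:halfturn}

Let $(Y, \omega_Y)$ be a closed connected symplectic manifold with a nontrivial
Hamiltonian action of $SU(2)$, and let $\mu$ be the equivariant moment map.
Fix a nonzero $\xi \in \mathfrak{su}(2)$ such that $\exp \xi$ acts trivially,
and put
$$y = \langle \mu, \xi \rangle, \qquad \rho_t = \phi^t_y, \qquad
b = \max y - \min y.$$
Then $\rho_1$ is the identity. The kernel of the action lies in the center
$\{\pm 1\}$. Hence $b > 0$, and $\Ad \exp(t\xi)$ is a rotation through the angle
$2\pi m t$ for some integer $m \geq 1$.

Choose $\xi'$ orthogonal to $\xi$ and of the same length, and put
$y' = \langle \mu, \xi' \rangle$.
The {\em half-turn} $R$ is the time-one map of $y'/2m$.
It is the action of an element of $SU(2)$ whose adjoint action sends $\xi$ to
$-\xi$. Therefore
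\begin{equation} \label{eqn:odd}
y \circ R = -y.
\end{equation}
In particular $y$ has range $[-b/2, b/2]$.
So does $y'$, because $\xi'$ is conjugate to $\xi$.

The basic example is the round sphere $S^2(b)$ of area $b$.
Here $y$ is the height function which generates one full turn about the vertical
axis in unit time, and $R$ is the rotation through $\pi$ about a horizontal axis.
The function $y$ pushes the area forward to Lebesgue measure on $[-b/2, b/2]$.

\begin{lemma} \label{lm:halfturn}
Let $W$ be a connected symplectic manifold and $K \subset W$ a compact set.
There is $g \in \Ham(W \times Y)$ with $\|g\| \leq b/2$ which equals
$\mathrm{id} \times R$ on a neighborhood of $K \times Y$.
In particular, $g$ preserves $K \times Y$ and its complement.
\end{lemma}

\begin{proof}
Let $\beta: W \to [0, 1]$ be smooth, compactly supported, and equal to $1$ on an
open set $K' \supset K$. Let $g$ be the time-one map of $\beta y'/2m$.
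This function takes values in $[-b/4, b/4]$, so $\|g\| \leq b/2$.
On $K' \times Y$ its vector field is $(0, X_{y'}/2m)$,
so $g = \mathrm{id} \times R$ there.
\end{proof}

\begin{lemma} \label{lm:odd}
Let $H$ be a compactly supported function on $W \times Y$ such that
$H(x, Rp) = -H(x, p)$ for all $(x, p)$. Then there is $g \in \Ham(W \times Y)$
with $\|g\| \leq b/2$ such that
$$\phi^t_H = [\phi^{t/2}_H, g] \qquad \text{for all } t \in \bR.$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{lm:halfturn} to a compact set $K$ such that $K \times Y$
contains the support of $H$. On $K \times Y$ we have $H \circ g = -H$ by
assumption, and on the complement both sides vanish.
Hence $g^{-1} \phi^{-t/2}_H g = \phi^{t/2}_H$.
Multiplying on the left by $\phi^{t/2}_H$ gives the formula.
\end{proof}

\section{A second product structure}
\label{sec:second}

Let $D(A) = \{z \in \bC: \pi|z|^2 < A\}$ be the open disc of area $A$.
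Write $u = \pi|z|^2$ and $z = |z|e^{2\pi i\theta}$, so that the area form is
$du \wedge d\theta$, with $\theta \in \bR/\bZ$.
From now on we assume
$$A > b,$$
and we work on $D(A) \times Y$ with the product form.
The functions $u$ and $y$ Poisson commute, hence so do any two smooth functions
of $(u, y)$. Put
$$w = u + y, \qquad I = (b/2,\, A - b/2), \qquad V = w^{-1}(I).$$
Give the annulus $I \times \bR/\bZ$ the form $dw \wedge d\theta$.
Since $u = w - y > 0$ on $V$, the angle $\theta$ is defined there.

\begin{lemma} \label{lm:Psi}
The map
$$\Psi: V \to (I \times \bR/\bZ) \times Y, \qquad
\Psi(u, \theta, p) = (u + y(p),\, \theta,\, \rho_{-\theta}(p))$$
is a symplectomorphism, and it preserves the function $y$.
\end{lemma}

\begin{proof}
The map is well defined because $\rho_1$ is the identity, and it preserves $y$
because $\rho_t$ does. If $w \in I$ and $p \in Y$, then $0 < w - y(p) < A$.
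Hence $(w, \theta, p) \mapsto (w - y(p), \theta, \rho_{\theta}(p))$ is a smooth
inverse. The pullback of $\omega_Y$ by $(\theta, p) \mapsto \rho_{-\theta}(p)$ is
$$\omega_Y - d\theta \wedge \iota_{X_y}\omega_Y = \omega_Y + d\theta \wedge dy.$$
Therefore
$$\Psi^*(dw \wedge d\theta + \omega_Y)
= (du + dy) \wedge d\theta + \omega_Y + d\theta \wedge dy
= du \wedge d\theta + \omega_Y.$$
\end{proof}

Fix $\delta > 0$ with $b + 2\delta < A$, and a smooth nonincreasing function
$\chi: \bR \to [0, 1]$ such that
$$\chi(s) = 1 \;\text{ for } s \leq b/2 + \delta, \qquad
\chi(s) = 0 \;\text{ for } s \geq b/2 + 2\delta.$$
Define
$$T = y\, \chi(u + y).$$
This function vanishes for $u \geq b + 2\delta$, so it has compact support in
$D(A) \times Y$. It is odd in $y$ with respect to the product structure $\Psi$,
but its support is not contained in $V$, so Lemma \ref{lm:odd} does not apply.
We have instead the following

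\begin{proposition} \label{prop:key}
There is $g \in \Ham(D(A) \times Y)$ with $\|g\| \leq b/2$ such that
$$\phi^{2k}_T = [\phi^k_T, g] \qquad \text{for all } k \in \bZ.$$
\end{proposition}

\begin{proof}
Let $J = [b/2 + \delta,\, b/2 + 2\delta] \subset I$ and $Z = w^{-1}(J)$.
The flow of $T$ preserves $w$.
On the open set $\{w < b/2 + \delta\}$ we have $T = y$, so there
$\phi^t_T = \mathrm{id} \times \rho_t$.
On the open set $\{w > b/2 + 2\delta\}$ we have $T = 0$.
It follows that for every integer $k$,
\begin{equation} \label{eqn:outside}
\phi^k_T = \mathrm{id} \quad \text{outside } Z.
\end{equation}

Apply Lemma \ref{lm:halfturn} with $W = I \times \bR/\bZ$ and
$K = J \times \bR/\bZ$. Transport the resulting map to $V$ by $\Psi$, and extend
it by the identity. We get $g \in \Ham(D(A) \times Y)$ with $\|g\| \leq b/2$,
which preserves $Z$ and its complement.
On a neighborhood of $Z$ it satisfies $w \circ g = w$ and $y \circ g = -y$,
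hence $T \circ g = -T$.

A trajectory of $-T$ which starts in $Z$ stays in $Z$, so it is also a
trajectory of $T \circ g$. Thus
\begin{equation} \label{eqn:reverse}
g^{-1} \phi^{-k}_T g = \phi^k_T
\end{equation}
holds on $Z$. Outside $Z$ both sides of (\ref{eqn:reverse}) are the identity, by
(\ref{eqn:outside}) and because $g$ preserves the complement of $Z$.
So (\ref{eqn:reverse}) holds everywhere, and we multiply it on the left by
$\phi^k_T$.
\end{proof}

\section{Nonnegative Hamiltonians with bounded flows}
\label{sec:bounded}

We keep the notation of \S \ref{sec:second}. Consider the function
$$E(u, y) = y\,\big(\chi(u - y) - \chi(u + y)\big).$$
It is even in $y$. Since $\chi$ is nonincreasing, the two factors never have
opposite signs, so $0 \leq E \leq b/2$. Moreover,
\begin{equation} \label{eqn:support}
E(u, y) = 0 \qquad \text{if } u - |y| \geq b/2 + 2\delta.
\end{equation}
Let $\gamma: \bR \to [0, 1]$ be any smooth function such that
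\begin{equation} \label{eqn:gamma}
\gamma(s) + \gamma(-s) = 1.
\end{equation}
For instance $\gamma$ may be the constant $1/2$. Set
$$F = \gamma(y)\, E(u, y).$$
Then $0 \leq F \leq b/2$, and $F$ is supported in the compact set
$\{u \leq b + 2\delta\}$.

\begin{lemma} \label{lm:integral}
$\int_{D(A) \times Y} F = \int_Y y^2 > 0$.
\end{lemma}

\begin{proof}
For fixed $y \in [-b/2, b/2]$, we have
$$\int_0^A \big(\chi(u - y) - \chi(u + y)\big)\, du
= \int_{-y}^{y} \chi(s)\, ds = 2y.$$
Hence the integral of $F$ is $\int_Y 2\gamma(y)\, y^2$.
The half-turn preserves volume, so by (\ref{eqn:odd}) this equals
$\int_Y (\gamma(y) + \gamma(-y))\, y^2 = \int_Y y^2$.
\end{proof}

\begin{lemma} \label{lm:sum}
The function $H = F + T$ satisfies $H(u, -y) = -H(u, y)$.
\end{lemma}

\begin{proof}
By (\ref{eqn:gamma}) we have $F(u, y) + F(u, -y) = E(u, y)$, while
$$T(u, y) + T(u, -y) = y\chi(u + y) - y\chi(u - y) = -E(u, y).$$
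\end{proof}

\begin{theorem} \label{thm:local}
Let $Y$ be a closed connected symplectic manifold with a nontrivial Hamiltonian
$SU(2)$-action, let $b$ be as in \S \ref{sec:halfturn}, and let $A > b$.
Then the compactly supported function $F \geq 0$ on $D(A) \times Y$ has positive
integral, and in $\Ham(D(A) \times Y)$ we have
$$\|\phi^t_F\| \leq \frac{5b}{2} \qquad \text{for all } t \in \bR.$$
For every $k \in \bZ$, the map $\phi^{2k}_F$ is a product of two commutators.
\end{theorem}

\begin{proof}
The integral is positive by Lemma \ref{lm:integral}.
By Lemma \ref{lm:sum} and (\ref{eqn:odd}), we can apply Lemma \ref{lm:odd} to
$H$, with $W = D(A)$. Call the resulting map $g_1$, and let $g_2$ be the map
given by Proposition \ref{prop:key}. Since $F = H - T$ and $\{H, T\} = 0$,
$$\phi^{2k}_F = \phi^{2k}_H\, \phi^{-2k}_T = [\phi^k_H, g_1]\, [\phi^{-k}_T, g_2].$$
By (\ref{eqn:commutator}) this has norm at most $2\|g_1\| + 2\|g_2\| \leq 2b$.
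Any real $t$ can be written as $2k + r$ with $|r| \leq 1$, and
$\|\phi^r_F\| \leq b/2$ because $0 \leq F \leq b/2$.
\end{proof}

\begin{corollary} \label{cor:surface}
Let $\Sigma$ be a closed connected symplectic surface of area greater than $2b$.
Then $\Sigma \times Y$ has a bounded Ostrover flow.
\end{corollary}

\begin{proof}
Choose $A > b$ and $A' > 2A$ with $A'$ less than the area of $\Sigma$, and embed
$D(A')$ in $\Sigma$. The disc $D(A)$ is displaced by a compactly supported
Hamiltonian diffeomorphism of $D(A')$.
So $D(A) \times Y$ is displaceable in $\Sigma \times Y$,
and Theorem \ref{thm:local} applies.
\end{proof}

\begin{remark}
There is no conflict with (\ref{eqn:Ostrover}).
The identity in Proposition \ref{prop:key} holds in the Hamiltonian group, but on
the universal cover its two sides differ by a loop. Commutators have zero Calabi
invariant, and $\int T = -\int F$ by Lemma \ref{lm:sum}.
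So this loop has Calabi invariant $-2k\int_Y y^2$.
It is a loop of the kind considered by Kislev \cite{Kis}.
\end{remark}

\section{Darboux charts in products of spheres}
\label{sec:spheres}

The symplectic form is not exact on $D(A) \times Y$.
We now use the freedom in the choice of $\gamma$ to move the support into a
Darboux chart, where the Calabi invariant depends only on the time-one map. Let
$$M = S^2(a_1) \times \cdots \times S^2(a_n), \qquad n \geq 2,$$
and assume that the areas are not all equal.
We number the factors so that $a_1 > a_2$.
Let $y_j \in [-a_j/2, a_j/2]$ be the height function of the $j$-th factor.
Identify the complement of the north pole in this factor with $D(a_j)$, in such
a way that $\pi|z_j|^2 = y_j + a_j/2$.

Fix $\epsilon > 0$ smaller than $(a_1 - a_2)/2$ and smaller than every $a_j/2$.
Let $U_{\epsilon} \subset \bC^n$ be defined by
$$\pi|z_1|^2 + \pi|z_2|^2 < a_2 + \epsilon, \qquad
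\pi|z_j|^2 < \frac{a_j}{2} + \epsilon \quad (2 \leq j \leq n).$$
This is a bounded convex open set whose closure lies in
$D(a_1) \times \cdots \times D(a_n)$. So we may regard it as a Darboux chart of $M$.

\begin{lemma} \label{lm:displace}
The chart $U_{\epsilon}$ is displaceable in $M$.
\end{lemma}

\begin{proof}
On the closure of $U_{\epsilon}$ we have
$$y_1 + y_2 = \pi|z_1|^2 + \pi|z_2|^2 - \frac{a_1 + a_2}{2}
\leq \epsilon - \frac{a_1 - a_2}{2} < 0.$$
The product of the half-turns of the first two factors changes the sign of
$y_1 + y_2$.
\end{proof}

\begin{theorem} \label{thm:main}
Let $M = S^2(a_1) \times \cdots \times S^2(a_n)$ with $a_1 > a_2$.
There is a smooth function $G \geq 0$, with compact support in the displaceable
Darboux chart $U_{\epsilon}$, such that
$$\int_M G = \frac{a_2^3}{12}\, a_3 \cdots a_n, \qquad
\sup_{t \in \bR} \|\phi^t_G\| \leq \frac{5a_2}{2} + a_3 + \cdots + a_n.$$
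For every $k \in \bZ$, the map $\phi^{2k}_G$ is a product of $n$ commutators in
$\Ham(M)$.
\end{theorem}

\begin{proof}
Take $Y = S^2(a_2) \times \cdots \times S^2(a_n)$, with $SU(2)$ acting on the
factor $S^2(a_2)$ only. Thus $y = y_2$ and $b = a_2$.
Take $A = a_1$, $u = \pi|z_1|^2$ and $\delta = \epsilon/5$, so that
$b + 2\delta < A$. Choose $\gamma$ satisfying (\ref{eqn:gamma}) with
$\gamma(s) = 0$ for $s \geq \delta$.
Let $F_2$ be the function $F$ of \S \ref{sec:bounded}, extended by zero to $M$.
Define inductively
$$F_j = 2\gamma(y_j)\, F_{j-1} \quad (3 \leq j \leq n), \qquad G = F_n.$$
Each $F_j$ is a nonnegative smooth function of $y_1, \dots, y_j$.

We first locate the support. At a point where $G \neq 0$ we have $y_j < \delta$
for all $j \geq 2$, that is, $\pi|z_j|^2 < a_j/2 + \delta$.
By (\ref{eqn:support}) we also have $u - |y_2| < a_2/2 + 2\delta$.
Since $y_2 + |y_2| < 2\delta$, it follows that
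$$\pi|z_1|^2 + \pi|z_2|^2 = (u - |y_2|) + (y_2 + |y_2|) + \frac{a_2}{2}
< a_2 + 4\delta.$$
As $4\delta < \epsilon$, the support of $G$ is a compact subset of $U_{\epsilon}$.

Next, for $j \geq 3$ the difference
$$F_j - F_{j-1} = (2\gamma(y_j) - 1)\, F_{j-1}$$
is odd in $y_j$. So its integral vanishes, and Lemma \ref{lm:integral} gives
$$\int_M G = \int_M F_2 = a_3 \cdots a_n \int_{-a_2/2}^{a_2/2} s^2\, ds
= \frac{a_2^3}{12}\, a_3 \cdots a_n.$$

Finally, apply Lemma \ref{lm:odd} to $F_j - F_{j-1}$, with $S^2(a_j)$ in the role
of $Y$ and the product of the other factors in the role of $W$.
At every time, the flow of $F_j - F_{j-1}$ is a commutator, of norm at most $a_j$
by (\ref{eqn:commutator}). Functions of $y_1, \dots, y_n$ Poisson commute, so
$$\phi^t_G = \phi^t_{F_2}\, \phi^t_{F_3 - F_2} \cdots \phi^t_{F_n - F_{n-1}}.$$
The remaining assertions now follow from Theorem \ref{thm:local}.
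\end{proof}

Consequently, the kernel of the Calabi homomorphism is at bounded distance from
every diffeomorphism generated in the chart.

\begin{corollary}
Let $M$ be as in Theorem \ref{thm:main}. For every
$\phi \in \Ham(U_{\epsilon})$ there is $\psi \in \Ham(U_{\epsilon})$ with
$\Cal_{U_{\epsilon}}(\psi) = 0$ such that, in $\Ham(M)$,
$$\|\psi^{-1}\phi\| \leq \frac{5a_2}{2} + a_3 + \cdots + a_n.$$
\end{corollary}

\begin{proof}
Take $\psi = \phi\, \phi^{-t}_G$ with $t = \Cal_{U_{\epsilon}}(\phi)/\int_M G$.
\end{proof}

\section{Calabi quasimorphisms and classification}
\label{sec:consequences}

Putting Theorem \ref{thm:main} together with the results recalled in
\S \ref{sec:Hofer}, we obtain a complete answer for products of spheres.

\begin{theorem} \label{thm:spheres}
For $M = S^2(a_1) \times \cdots \times S^2(a_n)$ the following are equivalent:
\begin{itemize}
\item[(a)] $a_1 = \cdots = a_n$.
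\item[(b)] Every Ostrover flow on $M$ is unbounded.
\item[(c)] $\Ham(M)$ has a Calabi quasimorphism.
\end{itemize}
\end{theorem}

\begin{proof}
If (a) holds, then $M$ is a monotone product of projective lines,
and (b) and (c) were recalled in \S \ref{sec:Hofer}.
If (a) fails, the function $G$ of Theorem \ref{thm:main} generates a bounded
Ostrover flow, so (b) fails. Also, each $\phi^{2k}_G$ is a product of $n$
commutators, so every quasimorphism on $\Ham(M)$ is bounded on these maps.
A Calabi quasimorphism would take the values
$\Cal_{U_{\epsilon}}(\phi^{2k}_G) = 2k\int_M G$ on them. Hence (c) fails.
\end{proof}

No continuity is assumed in (c). By contrast, for $n = 2$ the universal cover of
$\Ham(M)$ has a Calabi quasimorphism also when the areas differ \cite{Ost2}.
The theorem shows as well that the condition $A > b$ in Theorem \ref{thm:local}
is needed for the conclusion of Theorem \ref{thm:main}.

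\begin{corollary}
A closed, simply connected, minimal symplectic four-manifold has a bounded
Ostrover flow if and only if it is symplectomorphic to
$S^2(a_1) \times S^2(a_2)$ with $a_1 \neq a_2$.
\end{corollary}

\begin{proof}
Let $M$ be such a four-manifold. If $b_2(M) = 1$, then $M$ has Euler
characteristic $3$ and signature $1$, so $c_1^2 = 9$.
Hence the minimal Chern number is $3$, and Theorem \ref{thm:descent}(b) applies.
Suppose that $b_2(M) > 1$. If $M$ is neither rational nor ruled, its quantum
product is undeformed (see McDuff-Salamon \cite{McD-Sal}), and
Theorem \ref{thm:descent}(a) applies. Otherwise $M$ is diffeomorphic to
$S^2 \times S^2$. It is then symplectomorphic to some
$S^2(a_1) \times S^2(a_2)$ by Lalonde-McDuff \cite{Lal-McD2},
and we conclude by Theorem \ref{thm:spheres}.
\end{proof}

\begin{remark}
For $n = 2$ the domain $U_{\epsilon} \subset \bC^2$ is part of a round ball of
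capacity $a_2 + \epsilon$, which is slightly more than the Gromov width $a_2$ of
$M$. The construction does not give a bounded Ostrover flow supported in an
embedded round ball. Nor does it bound the diameter of $\Ham(M)$: it shows that
a displaceable support and a nonzero Calabi invariant are not enough to make a
flow unbounded.
\end{remark}

\end{document}
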